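\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Lattice points for almost every rotation]{Lattice points for almost every rotation: the optimal exponent in dimension four and an asymptotic formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lattice points, convex domains, theta series, Petersson formula.}

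\begin{abstract}
For every compact convex domain $\B\subset\R^4$ with the origin in its interior, the lattice remainder $P_{\theta\B}(t)$ is $O(t^{2+\eps})$ for almost every rotation $\theta$. No smoothness or curvature is assumed, and the exponent is optimal. For smooth domains in any dimension $d\ge4$, the remainder of almost every rotation equals an explicit function independent of $\theta$ up to $O(t^{d/2+\eps})$. In particular it is $O(t^{d/2+\eps})$ if the radial function is a Morse function. For smooth convex domains in $\R^3$ we obtain the exponent $34/23$.
\end{abstract}

\maketitle

\section{Introduction}

For a compact convex domain $\B\subset\R^d$ having the origin as an interior point, the lattice point problem asks for the order of growth of
\[
P_\B(t)=\#(t\B\cap\Z^d)-|\B|t^d .
\]
Convexity alone yields $O(t^{d-1})$, which is attained by a cube. For the unit ball $\mathbb B$ it is classical that
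\begin{equation}\label{ball}
P_{\mathbb B}(t)=O(t^2\log t)\quad(d=4),\qquad P_{\mathbb B}(t)=O(t^{d-2})\quad(d\ge5),
\end{equation}
and the jumps of $P_{\mathbb B}$ show that the exponent $d-2$ cannot be lowered.

The exponent $d-2$ is conjectured for all smooth boundaries of positive curvature in dimension $d\ge3$. Hlawka \cite{Hl} obtained $d-2+2/(d+1)$, and this was lowered by Kr\"atzel and Nowak \cite{KN}, M\"uller \cite{Mu} and Guo \cite{G1}. Guo's exponents are $231/158$ for $d=3$ and $2+9/26$ for $d=4$.

Flat points can enlarge the remainder considerably. For the super sphere $x_1^p+\dots+x_d^p\le1$ with even $p>d+1$, Randol \cite{Ra} found the exact exponent $(d-1)(1-1/p)$. This effect comes from rational normal directions and is destroyed by a typical rotation. For smooth convex domains of finite type, Iosevich, Sawyer and Seeger \cite{ISS} recovered Hlawka's bound, up to a logarithm, for almost every rotation. Under the same hypotheses Guo \cite{G2} proved that
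\begin{equation}\label{guo}
P_{\theta\B}(t)=O_\theta(t^{d-2+2/(d+1)-\zeta_d})\quad\text{for a.e. }\theta\in SO(d)
\end{equation}
with an explicit $\zeta_d>0$. The exponent is $1.4997\ldots$ for $d=3$ and $2.3997\ldots$ for $d=4$. This is still the best result recorded in the recent survey of Schlie \cite{Sc}.

We improve \eqref{guo} for every $d\ge3$ and remove the finite type hypothesis. In dimension four we reach the optimal exponent, with no assumption on the boundary.

\begin{theorem}\label{four}
If $\B\subset\R^4$ is any compact convex domain with the origin in its interior, then for a.e. $\theta\in SO(4)$ and every $\eps>0$,
\[
P_{\theta\B}(t)=O_{\theta,\eps}(t^{2+\eps}).
\]
\end{theorem}

In higher dimensions we can go far below $d-2$ by isolating the obstruction responsible for the case of the ball. It is the rotational mean
\begin{equation}\label{mean}
\overline P_\B(t):=\int_{SO(d)}P_{\theta\B}(t)\,d\theta=\int_{S^{d-1}}P_{\mathbb B}(t\rho(u))\,d\sigma(u),
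\end{equation}
where $\rho(u)=\max\{r:ru\in\B\}$ is the radial function.

\begin{theorem}\label{asym}
If $\B\subset\R^d$ $(d\ge4)$ is a compact convex domain with a smooth boundary and the origin in its interior, then for a.e. $\theta\in SO(d)$ and every $\eps>0$,
\[
P_{\theta\B}(t)=\overline P_\B(t)+O_{\theta,\eps}(t^{d/2+\eps}).
\]
\end{theorem}

\begin{corollary}\label{cor}
Suppose in addition that $d\ge5$ and that $\int e^{i\lambda\rho^2}d\sigma=O(|\lambda|^{-\gamma})$ for some $\gamma>0$. Then for a.e. $\theta$,
\[
P_{\theta\B}(t)=O_{\theta,\eps}(t^{d-2-2\gamma}+t^{d/2+\eps}).
\]
In particular the remainder is $O_{\theta,\eps}(t^{d/2+\eps})$ if the critical points of $\rho$ are nondegenerate, as they are for the super spheres with even $p\ge4$. The exponent is less than $d-2$ for every analytic boundary other than a sphere centered at the origin.
\end{corollary}

Both theorems come from maximal inequalities which do not use convexity. By a \emph{star domain} we mean a set $\{ru:u\in S^{d-1},\ 0\le r\le\rho(u)\}$, where $\rho$ is a Borel function lying between two positive constants.

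\begin{theorem}\label{max}
Let $\B\subset\R^d$ $(d\ge4)$ be a star domain and let $T\ge2$.

{\rm(i)} We have
\[
\Big\|\sup_{T\le t\le2T}|P_{\theta\B}(t)|\Big\|_{L^2(SO(d))}\lesssim
\begin{cases}T^{2+\eps}&\text{if }d=4,\\ T^{d-2}&\text{if }d\ge5.\end{cases}
\]

{\rm(ii)} If $\rho\in C^\infty(S^{d-1})$, then
\[
\Big\|\sup_{T\le t\le2T}|P_{\theta\B}(t)-\overline P_\B(t)|\Big\|_{L^2(SO(d))}\lesssim T^{d/2+\eps}.
\]
\end{theorem}

The constant in (ii) depends only on $d$, $\eps$ and bounds for $\rho$, $1/\rho$ and the derivatives of $\rho$. No estimate with this uniformity can have an exponent below $d/2-1/(d-1)$ (Proposition \ref{lower}). We do not close this gap, and we do not know whether (ii) needs smoothness when $d\ge5$.

In dimension three we do not reach the exponent $d-2$. That would settle the sphere problem, for which Bellotti and Kerr \cite{BK} recently obtained $55/42$. A separate argument gives the following improvement of \eqref{guo}. It is of interest when the curvature vanishes somewhere, since otherwise \cite{G1} is stronger.

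\begin{theorem}\label{three}
If $\B\subset\R^3$ is a compact convex domain with a smooth boundary and the origin in its interior, then $P_{\theta\B}(t)=O_{\theta,\eps}(t^{34/23+\eps})$ for a.e. $\theta\in SO(3)$ and every $\eps>0$.
\end{theorem}

\begin{remark}
For $d\ge4$ we expand in spherical harmonics and use theta series, as in the classical study of lattice points on spheres. The Rallis inner product formula bounds the variance in $\theta$ by a sum over cusp forms. The Petersson and Poisson formulas turn this into a sum over solutions of $ab\equiv1\pmod c$, as in Kuznetsov's work on the second moment of Hecke $L$-functions. The main point is to sum over all weights before estimating anything. What remains is an incidence problem between spheres and $\partial\B$, and for $d=4$ it can be solved without loss for an arbitrary boundary. Lemma \ref{partition} follows Yomdin's approach to Sard's theorem \cite{YC}. Section \ref{sec3} combines the framework of \cite{G2} with a derivative test of Heath-Brown \cite{HB}.
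\end{remark}

{\it Notations:} The invariant measures $d\theta$ on $SO(d)$ and $\sigma$ on $S^{d-1}$ have mass one. We put $e(x)=e^{2\pi ix}$, $\widehat f(\zeta)=\int f(x)e(-x\cdot\zeta)\,dx$, $i^s=e^{\pi is/2}$ and $\nu=d/2-1$. The number $r_d(n)$ of $k\in\Z^d$ with $|k|^2=n$ is $O(n^\nu)$ for $d\ge5$ and $O(n^{1+\eps})$ for $d=4$. Implicit constants may depend on $d$, $\B$ and the arbitrarily small number $\eps>0$. We may always suppose that $T$ is large. A quantity is \emph{negligible} if it is $O(T^{-j})$ for every $j$.

{\it Structure of the paper:} Section \ref{geo} contains geometric preliminaries. The variance is transformed in \S\ref{var} and estimated in \S\ref{ms}. The results for $d\ge4$ are deduced in \S\ref{secd}, and Theorem \ref{three} is proved in \S\ref{sec3}. Appendix \ref{appA} states quoted results, and Appendix \ref{appB} contains the estimate for theta series.

\section{Radial Functions and Thin Shells}\label{geo}

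In \S\S\ref{geo}--\ref{secd}, $d\ge4$ and $\rho$ is the radial function of a star domain. Given $\eta\ge0$, we call a Borel set $E\subset S^{d-1}$ \emph{$\eta$-regular} if the oscillation $\osc_E\rho$ is $O(\eta)$ and
\begin{equation}\label{reg}
\eta\,\sigma\{u\in E:|u-v|\le r,\ \rho(u)\in I\}\lesssim r^{d-2}|I|
\end{equation}
for all $v\in S^{d-1}$, $r>0$ and intervals $I$. If $\rho$ is constant, every Borel set is $0$-regular.

\begin{lemma}\label{partition}
If $\rho$ is smooth, then $S^{d-1}$ is a disjoint union of $O(T^\eps)$ Borel sets $E$, each of which either satisfies $\osc_E\rho\lesssim T^{-3}$ or is $\eta$-regular for some $\eta\ge T^{-3}$. The constants are independent of $T$.
\end{lemma}

\begin{proof}
Use the faces of $[-1,1]^d$ as coordinate charts, and cut them into cubes of side $\asymp T^{-\eps/d}$. On each cube a Taylor polynomial $p$ of degree $O_\eps(1)$ satisfies $\|\rho-p\|_{C^1}\lesssim T^{-4}$. Split the cube into the set where $\max_j|\partial_jp|\le T^{-3}$ and the $O(\log T)$ sets
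\[
E_{i,\eta}=\{\eta<|\partial_ip|=\max_j|\partial_jp|\le2\eta\},\qquad\eta=2^lT^{-3},\ l\ge0,
\]
where ties are given to the least index $i$. Split these further into connected components.

By Lemma \ref{semi} each set has $O(1)$ components, and any two points of a component are joined within it by a curve of length $O(1)$. So $p$, and hence $\rho$, oscillates on a component by $O(T^{-3})$ or $O(\eta)$ respectively. A line parallel to the $i$th axis meets $E_{i,\eta}$ in $O(1)$ intervals, on each of which $|\partial_i\rho|\ge\eta/2$. Fubini's theorem now gives \eqref{reg}.
\end{proof}

For a Borel set $E\subset S^{d-1}$ and $X\ge1$, consider the shell
\[
\Sigma=\{ru:u\in E,\ C^{-1}\le r\le C,\ |r-\rho(u)|\le C/X\},
\]
where $C$ is a fixed constant. A real Borel function $F$ is an \emph{$X$-shell function over $E$} if it vanishes outside $\Sigma$, is smooth in $r$, and satisfies $|\partial_r^jF(ru)|\lesssim_jX^j$ for all $j\ge0$. No regularity in $u$ is required. Note that
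\[
\|F\|_2^2\lesssim|\Sigma|\lesssim\m:=\sigma(E)/X .
\]
For $R\ge1$ we use the rotation invariant norm
\begin{equation}\label{norm}
\|f\|_{(R)}^2=\int\frac{|\widehat f(\zeta)|^2\,d\zeta}{(1+|\zeta|^2/R^2)^{d}}=\iint f(x)\overline{f(y)}R^d\Lambda(R(x-y))\,dx\,dy .
\end{equation}
The kernel $\Lambda$ is bounded and rapidly decreasing.

\begin{lemma}\label{bil}
Suppose that each of $f,g\in L^2(\R^d)$ vanishes outside an orthogonal image of $\Sigma$, and that $1+|\lambda|\asymp R$. Then $\|f\|_{(R)}^2\lesssim(R/X)\|f\|_2^2$ and
\[
\Big|\iint f(x)g(y)e(-2\lambda x\cdot y)\,dx\,dy\Big|\lesssim R^{-d/2}\|f\|_{(R)}\|g\|_{(R)}\lesssim\frac{R^{1-d/2}}X\|f\|_2\|g\|_2 .
\]
\end{lemma}

\begin{proof}
A ball of radius $r$ meets $\Sigma$ in measure $O(r^{d-1}/X)$. Schur's test applied to \eqref{norm} gives the first assertion, and with it the last inequality.

If $|\lambda|\le1$, the remaining inequality holds because the kernel, cut off smoothly, is bounded in $C_0^\infty$. If $|\lambda|>1$, take a cut-off $\chi$ equal to $1$ for $|y|\le C$, and put $h(y)=\chi(y)\widehat f(2\lambda y)$. By duality, the Leibniz rule and a change of variables,
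\[
\Big|\int gh\Big|\lesssim\|g\|_{(R)}\sum_{|\alpha|\le d}R^{-|\alpha|}\|D^\alpha h\|_2\lesssim R^{-d/2}\|g\|_{(R)}\sum_{|\alpha|\le d}\|x^\alpha\chi f\|_{(R)} .
\]
Multiplication by a fixed function in $C_0^\infty$ is bounded for $\|\cdot\|_{(R)}$, uniformly in $R\ge1$. This completes the proof.
\end{proof}

\section{The Variance over Rotations}\label{var}

For a bounded Borel function $F$ of bounded support, put
\[
\Delta_F(t,\theta)=\sum_{k\in\Z^d}F(\theta k/t)-\int_{SO(d)}\sum_{k\in\Z^d}F(\theta'k/t)\,d\theta',\qquad V_F(t)=\int|\Delta_F(t,\theta)|^2d\theta .
\]
Let $Y_{\ell,j}$ $(1\le j\le D_\ell)$ be a real basis, orthonormal in $L^2(\sigma)$, of the homogeneous harmonic polynomials of degree $\ell$. Expand $F(ru)=\sum F_{\ell,j}(r)Y_{\ell,j}(u)$. The term $\ell=0$ is the mean, and odd $\ell$ cancel between $k$ and $-k$. So Schur's orthogonality relations give
\begin{equation}\label{schur}
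V_F(t)=\sum_{\ell\ge2\text{ even}}\ \sum_jV_\ell\big((F_{\ell,j}(\sqrt n/t))_{n\ge1}\big),
\end{equation}
where
\[
V_\ell(\alpha)=\frac1{D_\ell}\sum_j\Big|\sum_{k\ne0}\alpha_{|k|^2}Y_{\ell,j}(k/|k|)\Big|^2 .
\]

From now on $c$ runs over the positive multiples of $4$. For $(b,c)=1$ let $\mu(b,c)=\big((\frac cb)\iota_b\big)^d$, where $\iota_b=1$ or $i$ according as $b\equiv1$ or $3\pmod4$. This is the conjugate of the $d$th power of the theta multiplier. It has period $c$ in $b$, and $\mu(1,c)=1$, $\mu(-1,c)=i^d$. Put
\[
S(m,n;c)=\sum_{\substack{a,b\bmod c\\ ab\equiv1\ (c)}}\mu(b,c)\,e\Big(\frac{am+bn}c\Big)
\]
and, for a finitely supported real sequence $\alpha$,
\[
Q_\ell(\alpha)=\sum_nn^\nu\alpha_n^2+\frac{2\pi}{i^{\ell+d/2}}\sum_c\sum_{m,n}\alpha_m\alpha_n(mn)^{\nu/2}\frac{S(m,n;c)}cJ_{\ell+\nu}\Big(\frac{4\pi\sqrt{mn}}c\Big).
\]
The next lemma is the arithmetic input. It is proved in Appendix \ref{appB}.

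\begin{lemma}\label{arith}
If $\ell\ge2$ is even and $\alpha$ is supported in $[1,N]$, then $Q_\ell(\alpha)\ge0$ and $V_\ell(\alpha)\lesssim N^\eps Q_\ell(\alpha)$, uniformly in $\ell$.
\end{lemma}

Fix a nonnegative $W\in C_0^\infty((1/2,8))$ equal to $1$ on $[1,4]$. For $a,b\in\Z$ and $\theta\in O(d)$ define
\begin{gather*}
q_{a,b}(x,y)=a|x|^2+b|y|^2-2x\cdot y,\\
I_\theta(a,b,c)=\int_0^\infty W\Big(\frac{c\xi}{T^2}\Big)\xi^{d/2}\iint F(x)F(\theta y)e(\xi q_{a,b}(x,y))\,dx\,dy\,\frac{d\xi}\xi .
\end{gather*}

\begin{proposition}\label{formula}
For every shell function $F$,
\[
\int_T^{2T}V_F(t)\frac{dt}t\lesssim T^{d+\eps}\bigg(\|F\|_2^2+\sup_{\theta\in O(d)}\Big|\sum_{c\le T^4}\ \sum_{\substack{a,b\in\Z,\ ab\ne1\\ ab\equiv1\ (c)}}\mu(b,c)I_\theta(a,b,c)\Big|\bigg).
\]
\end{proposition}

\begin{proof}
Insert Lemma \ref{arith} in \eqref{schur}, and integrate the nonnegative sum of the $Q_\ell$ against $W(t^2/T^2)t^{-d-1}dt$. By Parseval's identity the diagonal terms $\sum n^\nu\alpha_n^2$ contribute $O(\|F\|_2^2)$. Since $\ell+\nu\ge3$, we have $|J_{\ell+\nu}(x)|\lesssim x^3$ uniformly in $\ell$. Thus the term of $Q_\ell$ with modulus $c$ is at most $O(T^2(T^2/c)^3)$ times the diagonal. This justifies interchanging the sums, and shows that the moduli $c>T^4$ also contribute $O(\|F\|_2^2)$.

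Let
\[
G(x)=\tfrac12(F(x)+F(-x))-\int_{SO(d)}F(\theta x)\,d\theta
\]
be the projection of $F$ to the even degrees $\ell\ge2$. The Funk--Hecke formula states that
\[
i^{-\ell}J_{\ell+\nu}(\lambda)Y_{\ell,j}(u)=C_d\lambda^\nu\int e^{-i\lambda u\cdot v}Y_{\ell,j}(v)\,d\sigma(v).
\]
Hence the terms with modulus $c$, summed over $\ell$ and $j$, equal a constant depending only on $d$ times
\[
(ic)^{-d/2}\sum_{m,n}(mn)^\nu S(m,n;c)\iint G\Big(\frac{\sqrt mu}t\Big)G\Big(\frac{\sqrt nv}t\Big)e\Big(-\frac{2\sqrt{mn}\,u\cdot v}c\Big)d\sigma(u)d\sigma(v).
\]
Open $S(m,n;c)$, apply Poisson summation in $m$ and $n$, and substitute $x=\sqrt mu/t$, $y=\sqrt nv/t$. Up to another such constant we obtain, with $\xi=t^2/c$,
\begin{equation}\label{poisson}
t^d\sum_{\substack{a,b\in\Z\\ ab\equiv1\ (c)}}\mu(b,c)\,i^{-d/2}\xi^{d/2}\iint G(x)G(y)e(\xi q_{a,b}(x,y))\,dx\,dy .
\end{equation}

Consider the two terms $a=b=\pm1$. They are $O(t^d\xi^{d/2}\|F\|_2^2)$, so for them the moduli $c>T^4$ can be restored at an admissible cost. Their phases are $\xi|x-y|^2$ and $-\xi|x+y|^2$. The function $G$ is real and even, and the Fourier transform of $e(\pm\xi|x|^2)$ is $i^{\pm d/2}(2\xi)^{-d/2}e(\mp|\zeta|^2/4\xi)$. By the values of $\mu(\pm1,c)$ the powers of $i$ cancel. Writing $c=4|j|$, we find that these terms add up to
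\[
2^{-d/2}t^d\sum_{j\ne0}\int|\widehat G(\zeta)|^2e(j|\zeta|^2/t^2)\,d\zeta .
\]
Put $W_1(s)=W(1/s)/(2s)$ and $z=|\zeta|^2/T^2$. Integration in $t$ replaces $t^d\sum_{j\ne0}e(j|\zeta|^2/t^2)$ by
\[
\sum_{j\ne0}\widehat W_1(jz)=z^{-1}\sum_{n\ge1}W_1(n/z)-\widehat W_1(0),
\]
which is bounded for $z>0$. The interchange of sum and integrals is valid because $\int|\widehat G|^2|\zeta|^{-2}d\zeta<\infty$. So the terms with $ab=1$ contribute $O(\|F\|_2^2)$.

For the other terms of \eqref{poisson}, note that $G$ is the integral of $F\circ\theta$ against a signed measure on $O(d)$ of total variation $2$. Since $q_{a,b}(\theta x,\theta y)=q_{a,b}(x,y)$, the proposition follows.
\end{proof}

\section{A Mean Square Estimate}\label{ms}

\begin{proposition}\label{key}
Let $F$ be an $X$-shell function over $E$, where $1\le X\lesssim T^{d+3}$. Then
\[
\int_T^{2T}V_F(t)\frac{dt}t\lesssim T^{d+\eps}X^{\beta-1}\sigma(E),\qquad\beta=\frac{d-4}{2d-6}.
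\]
If $E$ is $\eta$-regular for some $\eta$, the same bound holds with $\beta=0$, uniformly in $\eta$.
\end{proposition}

\begin{proof}
Fix $\theta\in O(d)$, and split the sum in Proposition \ref{formula} into $O(\log T)$ blocks $T^2/\Xi\le c<2T^2/\Xi$, where $T^{-2}\le\Xi\le T^2$. In such a block $\xi$ lies in $\mathcal J=[\Xi/4,8\Xi]$. Put
\[
A=T^\eps(1+X/\Xi).
\]
If $|a|>A$, the phase $\xi q_{a,b}$ is a quadratic polynomial in $r=|x|$ with derivative of size $\asymp\Xi|a|$. Each integration by parts in $r$ gains a factor $X/(\Xi|a|)\le T^{-\eps}A/|a|$. The same applies to $b$. So the terms with $\max(|a|,|b|)>A$ have a negligible sum.

Here and below, the discarded terms are negligible even after division by $\m$, since their bounds contain the factor $\sigma(E)^2$. Let $\mathcal S$ be the part of the block with $|a|,|b|\le A$. Since $c$ divides the nonzero integer $ab-1$,
\begin{equation}\label{div}
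\text{each pair $(a,b)$ occurs in $\mathcal S$ with $O(T^\eps)$ values of $c$.}
\end{equation}

By Plancherel's theorem $|I_\theta(a,b,c)|\lesssim\m$. If $\Xi\ge X$, then $A\le2T^\eps$, and so $|\mathcal S|\lesssim T^{O(\eps)}\m$. We may therefore assume that $\Xi\le X$, so that
\begin{equation}\label{AXi}
X\le A\Xi\le2T^\eps X .
\end{equation}
In this range we prove three bounds.

\begin{claim}\label{c1}
$|\mathcal S|\lesssim T^{O(\eps)}\Xi^{(d-4)/2}\m$.
\end{claim}

\begin{claim}\label{c2}
If $\Xi\ge1$, then $|\mathcal S|\lesssim T^{O(\eps)}(X/\Xi)^{1/2}\m$.
\end{claim}

\begin{claim}\label{c3}
If $\Xi\ge1$ and $E$ is $\eta$-regular, then $|\mathcal S|\lesssim T^{O(\eps)}\m$.
\end{claim}

The first claim settles the case $d=4$, and the case $\Xi\le1$ for all $d$. Since $\min(\Xi^{(d-4)/2},(X/\Xi)^{1/2})\le X^\beta$, the three claims together prove the proposition.
\end{proof}

We shall use two elementary estimates. Integration by parts in $\xi$ gives, for every $j$,
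\begin{equation}\label{ibp}
|I_\theta(a,b,c)|\lesssim_j\Xi^{d/2}\iint\frac{|F(x)F(\theta y)|}{(1+\Xi^2q_{a,b}(x,y)^2)^j}\,dx\,dy .
\end{equation}
Also, $|x|\asymp1$ on $\Sigma$. So Parseval's identity in $\lambda$ gives, for every real $\lambda_0$ and all coefficients $z_a$,
\begin{equation}\label{pars}
\int_{\lambda_0}^{\lambda_0+1}\Big\|F(x)\sum_az_ae(\lambda a|x|^2)\Big\|_{L^2(dx)}^2d\lambda\lesssim\m\sum_a|z_a|^2 .
\end{equation}

\begin{proof}[Proof of Claim \ref{c1}]
Use \eqref{div} and \eqref{ibp} with $j=1$, and by positivity extend the sum to all $|a|,|b|\le A$. Then insert the identity
\[
\frac1{1+\Xi^2q^2}=\frac\pi\Xi\int_\R e^{-2\pi|\lambda|/\Xi}e(\lambda q)\,d\lambda .
\]
The sums over $a$ and $b$ now separate. With $f_\lambda(x)=|F(x)|\sum_{|a|\le A}e(\lambda a|x|^2)$ we get
\[
|\mathcal S|\lesssim T^\eps\Xi^{d/2-1}\int e^{-2\pi|\lambda|/\Xi}\Big|\iint f_\lambda(x)f_\lambda(\theta y)e(-2\lambda x\cdot y)\,dx\,dy\Big|\,d\lambda .
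\]
By Lemma \ref{bil}, \eqref{pars} and $d\ge4$, this is
\[
\lesssim\frac{T^\eps\Xi^{d/2-1}}X\int\frac{e^{-2\pi|\lambda|/\Xi}}{1+|\lambda|}\|f_\lambda\|_2^2\,d\lambda\lesssim\frac{T^\eps\Xi^{d/2-1}}XA\,\m\log T .
\]
Now apply \eqref{AXi}.
\end{proof}

\begin{proof}[Proof of Claim \ref{c2}]
Restrict $\xi$ to $\mathcal J$, and separate $c$ from $\xi$ by Mellin inversion of $W$. By \eqref{div},
\[
|\mathcal S|\lesssim T^\eps\sup_{s\in\R}\sum_{|a|,|b|\le A}|\mathcal K_s(a,b)|,
\]
where
\[
\mathcal K_s(a,b)=\int_{\mathcal J}\xi^{d/2+is}\iint F(x)F(\theta y)e(\xi q_{a,b}(x,y))\,dx\,dy\,\frac{d\xi}\xi .
\]
For unit vectors $(z_a)$ and $(z'_b)$, Lemma \ref{bil}, the Cauchy--Schwarz inequality in $\xi$ and \eqref{pars} give $|\sum z_az'_b\mathcal K_s(a,b)|\lesssim\Xi\m/X$. The absolute values of the entries of an $n\times n$ matrix sum to at most $n^{3/2}$ times its operator norm. Thus $|\mathcal S|\lesssim T^\eps A^{3/2}\Xi\m/X$, and \eqref{AXi} gives the claim.
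\end{proof}

\begin{proof}[Proof of Claim \ref{c3}]
Let $\rho_0$ be a value of $\rho$ on $E$. On $\Sigma$ we have $|x|^2=\rho_0^2+O(\eta+1/X)$. As $A/X\le2T^\eps$, it follows that
\[
q_{a,b}(x,y)=(a+b)\rho_0^2+O(A\eta+T^\eps)
\]
wherever $F(x)F(\theta y)\ne0$. By \eqref{ibp} we may discard all pairs except those with $|a+b|\lesssim T^\eps(1+A\eta)$.

Put $g_\tau(x)=F(x)e(\tau|x|^2)$. Lemma \ref{bil} gives
\[
|I_\theta(a,b,c)|\lesssim\int_{\mathcal J}\big(\|g_{a\xi}\|_{(\Xi)}^2+\|g_{b\xi}\|_{(\Xi)}^2\big)\frac{d\xi}\xi .
\]
Note that $a,b\ne0$, and that a given $\tau$ lies in $a\mathcal J$ for $O(|\tau|/\Xi)$ nonzero integers $a$. By \eqref{div}, the remaining pairs contribute
\begin{equation}\label{band}
\lesssim T^{O(\eps)}\frac{1+A\eta}\Xi\int_{|\tau|\le8A\Xi}\|g_\tau\|_{(\Xi)}^2\,d\tau .
\end{equation}
If $A\eta\le1$, the bound $\|g_\tau\|_{(\Xi)}^2\lesssim\Xi\m/X$ and \eqref{AXi} finish the proof.

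Suppose that $A\eta>1$. Majorize the range of $\tau$ by a nonnegative function whose Fourier transform is $O(A\Xi)$ and supported in $[-1/X,1/X]$. This is possible since $A\Xi\ge X$. By \eqref{norm}, the integral in \eqref{band} is
\[
\lesssim A\Xi\iint_{x,y\in\Sigma,\ ||x|^2-|y|^2|\le1/X}\Xi^d|\Lambda(\Xi(x-y))|\,dx\,dy .
\]
For fixed $x$, both $|y|$ and $\rho(y/|y|)$ are confined to intervals of length $O(1/X)$. By \eqref{reg}, the admissible $y$ with $|y-x|\le r$ have measure $O(r^{d-2}/(\eta X^2))$. So the double integral is $O(\m\,\Xi^2/(\eta X^2))$. Hence \eqref{band} is $\lesssim T^{O(\eps)}(A\Xi/X)^2\m$, and \eqref{AXi} gives the claim.
\end{proof}

\section{The Case $d\ge4$}\label{secd}

\begin{proof}[Proof of Theorem \ref{max}]
Let $N_E(t,\theta)$ count the $k\ne0$ for which $u=\theta k/|k|$ lies in $E$ and $|k|\le t\rho(u)$. Let $\overline N_E(t)$ be its mean in $\theta$, and put $\Delta_E=N_E-\overline N_E$. For $E=S^{d-1}$ we have $\Delta_E(t,\theta)=P_{\theta^{-1}\B}(t)-\overline P_\B(t)$. All norms below are taken in $L^2(SO(d))$.

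{\bf Step 1.} Fix a smooth nonincreasing function $\phi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. For a power of two $X\lesssim T^{d+3}$ put
\[
\Phi_X(ru)=1_E(u)\,\phi\big(X\log(r/\rho(u))\big).
\]
We show that, with $\beta$ as in Proposition \ref{key},
\begin{equation}\label{smoothmax}
\Big\|\sup_{t\asymp T}|\Delta_{\Phi_X}(t,\cdot)|\Big\|\lesssim T^{d/2+\eps}X^{\beta/2}.
\end{equation}
If $F$ is an $X$-shell function, so is $\tilde F=X^{-1}r\partial_rF$, and $t\partial_t\Delta_F=-X\Delta_{\tilde F}$. By the fundamental theorem of calculus and Proposition \ref{key},
\[
\Big\|\sup_{T\le t\le2T}|\Delta_F(t,\cdot)|\Big\|^2\lesssim X\int_T^{2T}(V_F(t)+V_{\tilde F}(t))\frac{dt}t\lesssim T^{d+\eps}X^\beta .
\]
This applies to each difference $\Phi_{2Y}-\Phi_Y$, $Y=1,2,4,\dots,X/2$, which is a $Y$-shell function. Moreover $\Phi_1(x)=\sum_{j\ge0}F_0(2^jx)$ for $x\ne0$, where $F_0(x)=\Phi_1(x)-\Phi_1(2x)$ is a $1$-shell function. We apply the same bound to $F_0$ at the scales $2^{-j}T$; the bounded scales contribute $O(1)$ in total. Summing gives \eqref{smoothmax}.

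The sum $\sum_{k\ne0}\Phi_X(\theta k/t)$ lies between $N_E(te^{-1/X},\theta)$ and $N_E(te^{1/X},\theta)$. Therefore
\begin{equation}\label{sandwich}
|\Delta_E(t,\theta)|\le\max_\pm|\Delta_{\Phi_X}(te^{\pm1/X},\theta)|+\big(\overline N_E(te^{2/X})-\overline N_E(te^{-2/X})\big),
\end{equation}
where
\begin{equation}\label{Nbar}
\overline N_E(t)=\sum_{n\ge1}r_d(n)\,\sigma\{u\in E:t^2\rho(u)^2\ge n\}.
\end{equation}

{\bf Step 2.} To prove (i), take $E=S^{d-1}$ and $X\asymp T^2$. For each $u$ only $O(1)$ integers $n$ contribute to the bracket in \eqref{sandwich}, so the bracket is $\lesssim\max_{n\lesssim T^2}r_d(n)$. The bound \eqref{smoothmax} becomes $T^{d/2+\beta+\eps}$. Here $\beta=0$ if $d=4$, and $d/2+\beta<d-2$ if $d\ge5$. Together with \eqref{ball} and \eqref{mean}, this gives (i).

{\bf Step 3.} To prove (ii), it suffices to show that
\begin{equation}\label{goal}
\Big\|\sup_{T\le t\le2T}|\Delta_E(t,\cdot)|\Big\|\lesssim T^{d/2+\eps}
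\end{equation}
for each set $E$ in Lemma \ref{partition}. Suppose first that $E$ is $\eta$-regular with $\eta\ge T^{-3}$, and take $X\asymp T^{d+3}$. By \eqref{reg} and \eqref{Nbar}, the bracket in \eqref{sandwich} is $O(T^d/(\eta X))=O(1)$. Since \eqref{smoothmax} holds with $\beta=0$, we get \eqref{goal}.

{\bf Step 4.} Suppose finally that $\rho=\rho_0+O(T^{-3})$ on $E$. For Borel $E'\subset S^{d-1}$ put
\[
\delta_n(E')=\#\{k:|k|^2=n,\ \theta k/|k|\in E'\}-r_d(n)\sigma(E'),
\]
regarded as a function of $\theta$. If $n$ is an integer nearest to $t^2\rho_0^2$, then
\begin{equation}\label{flat}
\Delta_E(t,\cdot)=\sum_{m<n}\delta_m(E)+\delta_n\big(E\cap\{\rho\ge\sqrt n/t\}\big).
\end{equation}
We now use the preceding results for the constant radial function $1$, with $X\asymp T^3$ and $\beta=0$. The sum over $m<n$ equals $\Delta_{\Phi_X}(\sqrt{n-1/2},\cdot)$, so it is covered by \eqref{smoothmax}.

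Next take $F(ru)=1_{E'}(u)\psi(X\log r)$, where $\psi$ is a cut-off equal to $1$ on $[-1,1]$. Then $V_F(t)=\|\delta_n(E')\|^2$ whenever $|\log(t/\sqrt n)|\le1/X$. So Proposition \ref{key} yields
\begin{equation}\label{single}
\sum_{n\asymp T^2}\|\delta_n(E')\|^2\lesssim T^{d+\eps}\sigma(E').
\end{equation}

We conclude by the Rademacher--Menshov argument. Order $E$ by decreasing $\rho$, breaking ties by the first coordinate. Let $L\asymp T^d$ be a power of two. Choose initial segments $\emptyset=E_0\subset\dots\subset E_L=E$ with $\sigma(E_j)=j\sigma(E)/L$. Every set $E\cap\{\rho\ge s\}$ lies between two consecutive $E_j$. So the last term of \eqref{flat} is at most $\max_j|\delta_n(E_j)|+O(1)$ in absolute value.

Each $E_j$ is a disjoint union of $O(\log T)$ dyadic blocks $E_{(h+1)2^l}\setminus E_{h2^l}$, and the measures of all such blocks add up to $O(\log T)$. By the Cauchy--Schwarz inequality and \eqref{single},
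\[
\sum_{n\asymp T^2}\big\|\max_j|\delta_n(E_j)|\big\|^2\lesssim T^{d+\eps}\log^2T .
\]
This proves \eqref{goal}.
\end{proof}

Theorems \ref{four} and \ref{asym} follow from Theorem \ref{max} by Chebyshev's inequality and the Borel--Cantelli lemma, applied with $T=2^j$ and a sequence $\eps\to0$.

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $\gamma\le(d-4)/4$. Put $g(y)=y_+^\nu\,\sigma\{\rho^2\ge y\}$. Near $0$ this function is $y_+^\nu$. Elsewhere it is a smooth multiple of a primitive of the distribution of $\rho^2$. Hence $|\widehat g(\lambda)|\lesssim|\lambda|^{-1-\gamma}$, and $g$ is continuous.

Insert Lemma \ref{hardy} in \eqref{Nbar} and apply Poisson summation. The frequency $0$ gives $|\B|t^d$, and so
\begin{equation}\label{explicit}
\overline P_\B(t)=\frac{\pi^{d/2}t^d}{\Gamma(d/2)}\sum_{\lambda\in\Q\setminus\{0\}}\mathfrak g(\lambda)\,\widehat g(t^2\lambda)+O(t^{d/4\cdot2}\log t).
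\end{equation}
The error is $O(t^{d/2}\log t)$. The first term is $\lesssim t^{d-2-2\gamma}\sum_qq^{1+\gamma-d/2}$, and this series converges because $\gamma<d/2-2$. Theorem \ref{asym} now gives the stated bound.

If $\rho$ is analytic and not constant, some $\gamma>0$ is admissible by van der Corput's lemma. If its critical points are nondegenerate, stationary phase gives $\gamma=(d-1)/2$. For a super sphere, the critical points of $\sum u_i^p$ on $S^{d-1}$ are those whose nonzero coordinates have equal modulus. The Hessian there is the direct sum of a positive definite form on the tangent vectors supported in those coordinates and a negative definite form in the other coordinates.
\end{proof}

\begin{remark}
Theorem \ref{asym} can determine the exact order. For the spheroid $|x|^2+x_1^2\le1$ with $d\ge7$, stationary phase shows that $|\lambda|^{3/2}e(\lambda)\widehat g(\lambda)$ has nonzero limits at $\pm\infty$. By \eqref{explicit} and dominated convergence, $P_{\theta\B}(t)=t^{d-3}(\Psi(t^2)+o(1))$ for a.e. $\theta$, where $\Psi$ is a nonzero almost periodic function.
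\end{remark}

We close this section by showing that the exponent $d/2$ is nearly optimal.

\begin{proposition}\label{lower}
Let $\B_a$ be the unit ball with center $(a,0,\dots,0)$. For large $T$,
\[
\int_{1/4}^{1/2}\Big\|\sup_{1\le t\le4T}|P_{\theta\B_a}(t)-\overline P_{\B_a}(t)|\Big\|^2_{L^2(SO(d))}da\gtrsim T^{d-2/(d-1)}.
\]
\end{proposition}

\begin{proof}
Let $u$ be the first column of $\theta$. Dirichlet's theorem gives $s\in[1,T]$ such that $su$ is within $O(T^{-1/(d-1)})$ of $\Z^d$. The set of $u$ for which this happens with some $s\in[1,c_0T]$ has measure $\lesssim T^{-1}\sum_{0<|k|\le2c_0T}|k|^{1-d}\lesssim c_0$. So $s\asymp T$ for at least half of all $u$. Fix such $u$ and $s$.

At $t=s/a\in[2s,4s]$ the ball $t\theta\B_a$ has center $su$. Thus $P_{\theta\B_a}(t)-\overline P_{\B_a}(t)$ equals
\[
D(t)=\sum_{k\ne0}(t/|k|)^{d/2}J_{d/2}(2\pi t|k|)\big(e(-sk\cdot u)-\widehat\sigma(sk)\big),
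\]
where the series converges as a distribution in $t$. Let $M=c_1T^{1/(d-1)}$ with $c_1$ small. Then the last factor is within $1/10$ of $1$ for $M\le|k|\le2M$. Test $D$ against
\[
h(t)=\psi(t/s)\,t^{-(d-1)/2}\sum_{M^2\le n\le4M^2}e(t\sqrt n),
\]
where $\psi\ge0$ is a bump function on $[2,4]$.

We use the asymptotic expansion of $J_{d/2}$. If $|k|^2\ne n$, then $||k|-\sqrt n|\gtrsim1/M$, and these terms are negligible by integration by parts. The terms with $|k|^2=n$ give $|\int Dh|\gtrsim sM^{(d-1)/2}$. Since $\|h\|_2^2\lesssim s^{2-d}M^2$, we conclude that
\[
\int_{1/4}^{1/2}|D(s/a)|^2da\asymp\frac1s\int_{2s}^{4s}|D(t)|^2dt\gtrsim s^{d-1}M^{d-3}\asymp T^{d-2/(d-1)}.
\]
Integration in $u$ completes the proof.
\end{proof}

\section{The Case $d=3$}\label{sec3}

Let $\B$ be as in Theorem \ref{three}, with indicator function $\chi$ and support function $H$. Let $K_\xi$ be the Gaussian curvature at a boundary point with exterior normal $\xi/|\xi|$. By Sard's theorem $K_u>0$ for a.e. $u\in S^2$, and changing variables by the Gauss map gives
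\begin{equation}\label{gauss}
\int K_u^{-1}d\sigma(u)\lesssim1,\qquad\sigma\{K_u\le\delta\}\lesssim\delta .
\end{equation}

We quote the following from \cite[\S\S2--4]{G2}. If $K_u>0$, then $K_\xi\asymp K_u$ for $|\xi-u|\le c_0K_u^2$, where $c_0>0$ is a constant, and
\begin{equation}\label{Hder}
\|\nabla^2H(u)\|\gtrsim1,\qquad|D^\alpha H(u)|\lesssim_\alpha K_u^{3-2|\alpha|}\quad(|\alpha|\ge2).
\end{equation}
If $K_u,K_{-u}\ge\delta>0$, then
\begin{equation}\label{stat}
\widehat\chi(\lambda u)=-\frac1{2\pi\lambda^2}\sum_\pm K_{\pm u}^{-1/2}e(\mp\lambda H(\pm u))+O(\lambda^{-3}\delta^{-8}).
\end{equation}

The next lemma replaces the finite type hypothesis. The use of differences of the section function is taken from Brandolini, Colzani and Travaglini \cite{BCT}.

\begin{lemma}\label{maxF}
For $R\ge2$, the function $\sup_{0<\lambda\le R}\lambda^2|\widehat\chi(\lambda u)|$ has norm $O(\log R)$ in $L^2(\sigma)$.
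\end{lemma}

\begin{proof}
Let $A_u(s)$ be the area of the section $\B\cap\{x\cdot u=H(u)-s\}$, so that $|\widehat\chi(\lambda u)|=|\widehat A_u(\lambda)|$. By Brunn's theorem $g=A_u^{1/2}$ is concave on its support. So for small $\tau>0$ we have $g\asymp g(\tau)$ on $[\tau/2,2\tau]$, and the size and variation of $g'$ there are $O(g(\tau)/\tau)$.

Decompose $A_u$ by a smooth dyadic partition at both ends of its support. Estimate the parts within $R^{-2}$ of the ends trivially, and integrate by parts twice in the others. This bounds the supremum by a constant times
\[
1+\sum_\pm\sum_\tau A_{\pm u}(\tau)/\tau ,
\]
where $\tau$ runs over $O(\log R)$ small dyadic numbers.

For $\tau/2\le s<\tau$, the second difference $A_u(s)-2A_u(s-\tau)+A_u(s-2\tau)$ equals $A_u(s)$. Plancherel's theorem therefore gives
\[
\tau A_u(\tau)^2\lesssim\int\min(1,|\tau\lambda|)^4|\widehat\chi(\lambda u)|^2d\lambda .
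\]
By \cite{BHI}, $\int|\widehat\chi(\lambda u)|^2d\sigma\lesssim\lambda^{-4}$. Hence $\int A_u(\tau)^2d\sigma\lesssim\tau^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Put $M_0=T^{12/23}$ and $\delta_0=M_0^{-1/6}$, so that
\[
T^2/M_0=TM_0\delta_0^{1/2}=T^{34/23}.
\]
Mollify at scale $1/M_0$ with a radial bump function $\psi\ge0$ of integral one, and apply Poisson summation. This gives
\[
\sup_{T\le t\le2T}|P_{\theta^{-1}\B}(t)|\lesssim\frac{T^2}{M_0}+T^3\sup_{T/2\le t\le3T}\Big|\sum_{k\ne0}\widehat\chi(t\theta k)\widehat\psi(k/M_0)\Big| .
\]
By the Borel--Cantelli lemma it suffices to show that the last term has mean $O(T^{34/23+O(\eps)})$ in $\theta$. The terms with $|k|>T^\eps M_0$ are negligible.

Among the remaining $k$, call those with $|k|\le M_0^{1/2}$ or $\min_\pm K_{\pm\theta k}<\delta_0$ \emph{exceptional}. By Lemma \ref{maxF}, \eqref{gauss} and the Cauchy--Schwarz inequality,
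\[
\int\sum_{k\text{ exceptional}}\Big(T^3\sup_t|\widehat\chi(t\theta k)|+T|k|^{-2}K_{\theta k}^{-1/2}\Big)d\theta\lesssim T^{1+O(\eps)}(M_0^{1/2}+M_0\delta_0^{1/2}),
\]
which is admissible. To the other $k$ we apply \eqref{stat}. The errors add up to $O(\delta_0^{-8}\log T)=O(T)$. The two signs give conjugate sums, so we are left with
\begin{equation}\label{mainsum}
T\sum_kw(k)e(-tH(\theta k)),\qquad w(x)=|x|^{-2}K_{\theta x}^{-1/2}\widehat\psi(x/M_0).
\end{equation}
By the preceding estimate, we may put any exceptional $k$ back into this sum.

For each nonexceptional $k$, take a dyadic cube containing it with side $\asymp T^{-\eps}|k|K_{\theta k}^2$; this side exceeds $1$. Keep the maximal cubes, which are disjoint, and extend \eqref{mainsum} to all their lattice points. On such a cube $Q$ we have $|x|\asymp M$ and $K_{\theta x}\asymp\delta$ for some dyadic $M\lesssim T^\eps M_0$ and $\delta\gtrsim\delta_0$. Its side is $L\asymp T^{-\eps}M\delta^2$. By \eqref{gauss}, the cubes with given $M$ and $\delta$ have total volume $O(M^3\delta)$. Since $K_\xi$ is a smooth function of the boundary point $\nabla H(\xi)$, \eqref{Hder} gives
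\begin{equation}\label{weight}
|w|+L|\nabla w|\lesssim M^{-2}\delta^{-1/2}\quad\text{on }Q.
\end{equation}

Fix a finite set of primitive vectors $v\in\Z^3$ on which no nonzero quartic form vanishes identically. As $\nabla^2H$ is homogeneous of degree $-1$, its second radial derivative at $x$ is $2|x|^{-2}\nabla^2H(x)$. Thus \eqref{Hder} yields
\[
M^{-3}\lesssim\max_v|\partial_v^4(H\circ\theta)|\lesssim M^{-3}\delta^{-5}\quad\text{on }Q.
\]
By \eqref{Hder} and the choice of $L$, each $\partial_v^4(H\circ\theta)$ agrees on $Q$ with a Taylor polynomial $p_v$ of degree $O_\eps(1)$, up to an error $O(T^{-1}M^{-3})$.

Partition $Q$ into $O(\log T)$ sets according to the first $v$ maximizing $|p_v|$, and the sign and dyadic size of that $p_v$. The lattice points of one such set lie on $O(L^2)$ lines of direction $v$, and each line meets the set in $O(1)$ intervals. On each interval Lemma \ref{hb} applies with $N\lesssim L$ and $TM^{-3}\lesssim\lambda\lesssim TM^{-3}\delta^{-5}$. By \eqref{weight} and partial summation, the cubes with given $M$ and $\delta$ contribute to \eqref{mainsum}
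\begin{align*}
&\lesssim T^{1+O(\eps)}M\delta^{1/2}\Big((TM^{-3}\delta^{-5})^{1/12}+L^{-1/12}+L^{-1/6}(TM^{-3})^{-1/24}\Big)\\
&\lesssim T^{O(\eps)}\big(T^{13/12}M_0^{3/4}+TM_0^{11/12}+(TM_0)^{23/24}\big).
\end{align*}
The three exponents of $T$ are $407/276$, $34/23$ and $35/24$, and $34/23$ is the largest. Summing over the $O(\log^2T)$ pairs $(M,\delta)$ finishes the proof.
\end{proof}

\appendix

\section{Quoted Results}\label{appA}

The first lemma can be found in Yomdin and Comte \cite[Chapter 4]{YC}.

\begin{lemma}\label{semi}
Let $Z\subset[-1,1]^n$ be a Boolean combination of at most $D$ sets defined by polynomial inequalities of degree at most $D$. Then $Z$ has $O_{n,D}(1)$ connected components. Any two points of a component are joined in it by a piecewise smooth curve of length $O_{n,D}(1)$.
\end{lemma}

The second is the fourth derivative case of Heath-Brown's \cite[Theorem 1]{HB}.

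\begin{lemma}\label{hb}
If $f\in C^4([0,N])$ is real and $|f^{(4)}|\asymp\lambda>0$, then
\[
\Big|\sum_{1\le n\le N}e(f(n))\Big|\lesssim N^{1+\eps}\big(\lambda^{1/12}+N^{-1/12}+N^{-1/6}\lambda^{-1/24}\big).
\]
\end{lemma}

The last two are in Iwaniec \cite[Chapters 3, 5, 10, 11]{Iw}. Let $\ell\ge2$ be even and put $\kappa=\ell+d/2$. Let $S_\kappa$ be the space of cusp forms $f(z)=\sum a_f(n)e(nz)$ of weight $\kappa$ on $\Gamma_0(4)$ whose multiplier is the $d$th power of the theta multiplier. It carries the Petersson product $\int f\bar g\,y^{\kappa-2}dx\,dy$. For each homogeneous harmonic polynomial $Y$ of degree $\ell$, it contains
\[
\vartheta_Y(z)=\sum_{k\in\Z^d}Y(k)e(|k|^2z).
\]
Put $\Gamma_\kappa=(4\pi)^{1-\kappa}\Gamma(\kappa-1)$.

\begin{lemma}[Petersson formula]\label{pet}
If $f$ runs over an orthonormal basis of $S_\kappa$, then
\[
\frac{\Gamma_\kappa}{(mn)^{(\kappa-1)/2}}\sum_f\overline{a_f(m)}a_f(n)=1_{m=n}+\frac{2\pi}{i^\kappa}\sum_c\frac{S(m,n;c)}cJ_{\kappa-1}\Big(\frac{4\pi\sqrt{mn}}c\Big).
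\]
\end{lemma}

\begin{lemma}\label{hardy}
For a reduced fraction $a/q$ put $\mathfrak g(a/q)=\big(q^{-1}\sum_{x\bmod q}e(ax^2/q)\big)^d$, which is $O(q^{-d/2})$. If $d\ge5$, then
\[
r_d(n)=\frac{\pi^{d/2}}{\Gamma(d/2)}n^\nu\sum_{\lambda\in\Q/\Z}\mathfrak g(\lambda)e(-n\lambda)+b(n).
\]
Here the $b(n)$ are the coefficients of a cusp form of weight $d/2$, and they satisfy $|\sum_{n\le x}b(n)|\lesssim x^{d/4}\log2x$ for $x\ge1$.
\end{lemma}

\section{Estimate of Theta Series}\label{appB}

We keep the notation of Appendix \ref{appA}.

\begin{proposition}\label{lift}
Let $C_\ell=1$ if $d\ge5$ and $C_\ell=\ell^\eps$ if $d=4$. For every $f\in S_\kappa$,
\[
\frac1{D_\ell}\sum_j|\langle\vartheta_{Y_{\ell,j}},f\rangle|^2\lesssim C_\ell\,\Gamma_\kappa\|f\|^2 .
\]
\end{proposition}

We deduce this from the Rallis inner product formula, which we now state. Let $\mathbb A$ be the ring of adeles of $\Q$. Let $\mathbf O$ be the orthogonal group of the anisotropic space $(\Q^d,|x|^2)$, and let $\chi_d$ be its discriminant character. Let $\omega$ be the Weil representation on the Schwartz space of $\mathbb A^d$. It is a representation of $SL_2(\mathbb A)$, or of the metaplectic cover if $d$ is odd. The theta lift of a cusp form $f$ is
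\[
\Theta(f,\varphi)(h)=\int_{SL_2(\Q)\backslash SL_2(\mathbb A)}\sum_{x\in\Q^d}(\omega(g)\varphi)(h^{-1}x)\,\overline{f(g)}\,dg,\qquad h\in\mathbf O(\Q)\backslash\mathbf O(\mathbb A).
\]

Suppose that $f=\otimes f_v$ lies in an irreducible cuspidal representation $\pi$ and is spherical at every odd prime. Suppose that $\varphi=\otimes\varphi_v$, where $\varphi_p$ is the indicator function of $\Z_p^d$ for odd $p$. The formula states that
\begin{equation}\label{rallis}
\frac{\|\Theta(f,\varphi)\|^2}{\|f\|^2}=C_d\,L^{(2)}\big(\tfrac d2-1,\pi\times\chi_d\big)\prod_{v=2,\infty}\int_{SL_2(\Q_v)}\langle\omega(g)\varphi_v,\varphi_v\rangle\frac{\overline{\langle\pi_v(g)f_v,f_v\rangle}}{\|f_v\|^2}\,dg,
\end{equation}
provided that the local integrals converge absolutely and the $L$-value is finite. Here $L^{(2)}$ is the standard $L$-function without its factors at $2$ and $\infty$. The constant $C_d$ absorbs measure normalizations and Dirichlet $L$-values depending only on $d$. The sesquilinear version of the formula depends on two cusp forms only through their matrix coefficient. In particular, forms in mutually orthogonal representations have orthogonal lifts.

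This is the anisotropic case of the formula, which needs no regularization. See Kudla and Rallis \cite{KR}, Li \cite{Li}, Yamana \cite{Ya}, and the account in Gan, Qiu and Takeda \cite[\S\S1, 11]{GQT}.

\begin{proof}[Proof of Proposition \ref{lift}]
Take $Y=Y_{\ell,1}$ and $\varphi_\infty(x)=Y(x)e^{-2\pi|x|^2}$. Let $\varphi_p$ be the indicator function of $\Z_p^d$ for all $p$. Regard $f\in S_\kappa$ as an adelic form. For $\theta\in SO(d)\subset\mathbf O(\R)$, the value $\Theta(f,\varphi)(\theta)$ is a fixed multiple of $\langle\vartheta_{Y\circ\theta^{-1}},f\rangle$. The lift is right invariant under the open compact group $\prod_p\mathbf O(\Z_p)$. By Schur's orthogonality relations,
\[
\frac1{D_\ell}\sum_j|\langle\vartheta_{Y_{\ell,j}},f\rangle|^2=\int_{SO(d)}|\langle\vartheta_{Y\circ\theta^{-1}},f\rangle|^2d\theta\lesssim\|\Theta(f,\varphi)\|^2 .
\]

By orthogonality we may assume that $f$ lies in one irreducible $\pi$. It is then factorizable: it is spherical at odd primes and of lowest weight at infinity, and these conditions define one-dimensional local spaces. We bound the three factors in \eqref{rallis}.

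{\it The real place.} Both $\varphi_\infty$ and $f_\infty$ are lowest weight vectors of weight $\kappa$. Their normalized matrix coefficients have modulus $\cosh(r/2)^{-\kappa}$, where $r$ is the hyperbolic distance from $i$ to $gi$. So the local integral is
\[
\lesssim\|\varphi_\infty\|_2^2\int_0^\infty\frac{\sinh r\,dr}{\cosh(r/2)^{2\kappa}}\lesssim\frac{\Gamma(\kappa)}{(4\pi)^\kappa(\kappa-1)}\lesssim\Gamma_\kappa .
\]

{\it The prime $2$.} The double coset of $\operatorname{diag}(2^j,2^{-j})$ under $SL_2(\Z_2)$ has measure $O(4^j)$, and on it $|\langle\omega(g)\varphi_2,\varphi_2\rangle|\lesssim2^{-jd/2}$. For $d\ge5$ the local integral is therefore $O(1)$. For $d=4$, $\pi$ comes from a holomorphic newform of level dividing $4$ and trivial character. Thus $\pi_2$ is tempered, by Deligne \cite{De} in the unramified case. The vector $f_2$ is fixed by a fixed open subgroup. By \cite{CHH} its normalized matrix coefficient is $O((j+1)2^{-j})$ on the double coset, and the integral is again $O(1)$.

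{\it The $L$-value.} Up to a twist, $L^{(2)}$ is the symmetric square $L$-function of a holomorphic newform if $d$ is even. If $d$ is odd it is the $L$-function of the Shimura lift, which is cuspidal since $\kappa>3/2$. By \cite{De} the Satake parameters have modulus one. So the value is at most $\zeta(3/2)^3$ in modulus if $d\ge5$. If $d=4$, it is the value at $1$ of the symmetric square $L$-function of a newform of weight $\kappa$ and level dividing $4$. This is well known to be $O(\kappa^\eps)$; see \cite[Chapter 5]{IK}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{arith}]
Let $g\in S_\kappa$ represent the functional $f\mapsto\sum_n\alpha_nn^{-\ell/2}a_f(n)$. Then
\[
V_\ell(\alpha)=\frac1{D_\ell}\sum_j|\langle\vartheta_{Y_{\ell,j}},g\rangle|^2,
\]
while Lemma \ref{pet} gives $Q_\ell(\alpha)=\Gamma_\kappa\|g\|^2\ge0$. So Proposition \ref{lift} proves the lemma unless $d=4$ and $\ell\ge CN^3$, with $C$ a large constant.

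In that case the bound $|J_{\ell+1}(x)|\le(x/2)^{\ell+1}/(\ell+1)!$ gives $Q_\ell(\alpha)\ge\frac12\sum n\alpha_n^2$. By the addition theorem,
\[
V_\ell(\alpha)=\sum_{k,l\ne0}\alpha_{|k|^2}\alpha_{|l|^2}\frac{\sin((\ell+1)\phi_{kl})}{(\ell+1)\sin\phi_{kl}},
\]
where $\phi_{kl}$ is the angle between $k$ and $l$. If $k$ and $l$ are not parallel, then $\sin\phi_{kl}\ge1/N$. There are $O(N^2)$ vectors in all, so such pairs contribute $O(\sum r_4(n)\alpha_n^2)$. By the Cauchy--Schwarz inequality, the parallel pairs contribute
\[
\lesssim\sum_{v\text{ primitive}}\ \sum_{j\ge1}j^2\alpha_{j^2|v|^2}^2\le\sum_n\alpha_n^2\sum_{j^2\mid n}j^2r_4(n/j^2).
\]
Both contributions are $O(N^\eps\sum n\alpha_n^2)$, as required.
\end{proof}

\end{document}
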